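# Unipotent factorization of holomorphic vector bundle automorphisms via braid varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a holomorphic vector bundle over a reduced Stein space of dimension $d$. We prove that a holomorphic automorphism of $E$ of determinant one is a product of unipotent holomorphic automorphisms if and only if it is null-homotopic, and that $18(d+1)$ factors then suffice. This solves the Gromov–Vaserstein problem for vector bundles, which was known for trivial bundles and in rank two. The bound depends neither on $E$ nor on its rank, and its linear growth in $d$ is optimal. The proof attaches a complete flow to each coordinate of a braid variety, and deduces an Oka principle for products of Borel subgroups whose relative positions jump. The theorem also holds for symplectic bundles, but fails for orthogonal bundles.

## 1. Introduction

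The Gromov–Vaserstein problem asks whether Gaussian elimination can be performed with holomorphic parameters. Vaserstein showed that a null-homotopic continuous map from a finite-dimensional normal space to $\mathrm{SL}_n(\mathbb C)$ is a finite product of unitriangular maps ([Vas88]). Gromov asked for a holomorphic version ([Gro89, 3.5.G]), and Ivarsson and Kutzschebauch proved one for all finite-dimensional Stein spaces ([IK12]). The symplectic groups were treated in [IKL23, Sch22]. See [HK25] for a survey.

A map to $\mathrm{SL}_n(\mathbb C)$ is an automorphism of a trivial bundle, so the problem makes sense for every vector bundle $E$. An automorphism of $E$ is *special* if its determinant is one, and *unipotent* if it is unipotent on every fiber. In general $E$ has no global flag, and its unipotent automorphisms may be forced to degenerate along subvarieties. Hultgren and Wold solved the continuous problem ([HW21]). Ioniţă and Kutzschebauch solved the holomorphic problem in rank two, by an argument whose second step is specific to that rank ([IoK23]). To our knowledge, the case of higher rank has remained open, and no explicit bound valid in all dimensions was known even in rank two.

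Our tool comes from braid varieties ([CGGLSS25]). A positive braid word $\mathbf i=(i_1,\dots,i_r)$ determines a product $B_{i_1}(z_1)\cdots B_{i_r}(z_r)$ in a semisimple group, and the braid variety $X(\mathbf i)\subset\mathbb C^r$ is defined by a Bruhat condition on this product. Huh, Jung, Kim and Park identified the coordinates $z_k$ with the PBW vectors of a bosonic extension ([HJKP26]). Their idea is to build the word outward from its $k$-th letter, using an admissible chain of $i$-boxes that starts at $[k,k]$. For each $k$, this produces a seed containing $z_k$ as a cluster variable.

In this paper, we use this outward construction to produce a complete flow for each letter. The $k$-th flow fixes $z_k$ and rescales the variables of the corresponding seeds. These flows lead to the following result (Theorem 6.2):

> *Every null-homotopic special holomorphic automorphism of a holomorphic vector bundle over a Stein space of dimension $d$ is a product of $18(d+1)$ unipotent holomorphic automorphisms.*

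We have not tried to optimize the constant $18$.

As in [IK12], we deform a continuous factorization by the Oka principle. As in [IoK23], we obtain unipotent automorphisms by clearing the denominators of meromorphic frames. The difference is that we treat all the frames at once. The relative positions of their flags jump along subvarieties, so each stratum of the base carries its own positive braid word. Our flows exist for every word, and together with a torus action they span the fibers of the multiplication map (Theorem 3.4). One application of the stratified Oka principle therefore suffices. We remark that Lu and Mi studied closely related complete Hamiltonian flows on generalized Bruhat cells ([LM18]).

The number of factors is governed by the length of a null-homotopy. Calder and Siegel bounded such lengths by Morse theory ([CS80]). We need a bound for sections of a group bundle that is uniform in the group. We obtain it from a maximum principle for the operator norm along the gradient flow of the energy. The null-homotopy is then distributed among the frames using a covering of high multiplicity, a device going back to Ostrand ([Ost65]).

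Section 2 collects background on semisimple groups and sprays. Section 3 constructs the flows, and Section 4 introduces charts of group bundles. Sections 5 and 6 prove the continuous and the holomorphic factorization. Section 7 gives applications to exponentials and congruence subgroups. Section 8 shows that linear growth is necessary and that the orthogonal analogue is false.

**Convention.**

(a) Complex spaces are reduced, second countable and finite-dimensional.

(b) For $f\in\mathcal O(X)$ we write $X_f=\{f\ne0\}$. Supports are closed in $X$.

(c) A section of a bundle of groups is *null-homotopic* if it is homotopic to the identity section through continuous sections.

## 2. Preliminaries

### 2.1. Semisimple groups

Let $\mathsf G$ be a connected complex semisimple group with opposite Borel subgroups $\mathsf B=\mathsf T\mathsf U$ and $\mathsf B_-=\mathsf T\mathsf U_-$. The Lie algebras of $\mathsf G,\mathsf B,\mathsf B_-,\mathsf T,\mathsf U,\mathsf U_-$ are $\mathfrak g,\mathfrak b,\mathfrak b_-,\mathfrak t,\mathfrak n,\mathfrak n_-$. Fix a pinning $\phi_i\colon\mathrm{SL}_2(\mathbb C)\to\mathsf G$ $(i\in I)$ and set
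$$
x_i(z)=\phi_i\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad
y_i(z)=\phi_i\begin{pmatrix}1&0\\z&1\end{pmatrix},\qquad
B_i(z)=\phi_i\begin{pmatrix}z&-1\\1&0\end{pmatrix}.
$$
For a word $\mathbf i=(i_1,\dots,i_r)$, put $B_{\mathbf i}(z)=B_{i_1}(z_1)\cdots B_{i_r}(z_r)$.

We use two standard forms of the Bruhat decomposition. First, the maps
$$
\mathbb C\times\mathsf B\to\mathsf Bs_i\mathsf B,\ (z,b)\mapsto B_i(z)b,
\qquad
\mathsf B_-\times\mathbb C\to\mathsf B_-s_i\mathsf B_-,\ (b,z)\mapsto bB_i(z)
\tag{2.1}
$$
are isomorphisms of varieties. Second, let $\mathbf j$ be a reduced word of a Weyl group element $w$. Put $\dot w=B_{\mathbf j}(0)$ and $\mathsf H_w=\mathsf B\cap\dot w^{-1}\mathsf B\dot w$. Then the maps
$$
\mathbb C^{\ell(w)}\to\mathsf Bw\mathsf B/\mathsf B,\ z\mapsto B_{\mathbf j}(z)\mathsf B,
\qquad
\mathbb C^{\ell(w)}\times\mathsf H_w\to\mathsf B\dot w,\ (z,h)\mapsto B_{\mathbf j}(z)h
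\tag{2.2}
$$
are isomorphisms.

### 2.2. Sprays and the Oka principle

Let $h\colon Z\to S$ be a holomorphic submersion of complex manifolds. By a *spray* for $h$ we mean a holomorphic map $s\colon Z\times\mathbb C^N\to Z$ such that $s(z,0)=z$, $h(s(z,t))=h(z)$, and $\partial_ts(z,0)$ has image $\ker dh_z$ for every $z$. If finitely many complete holomorphic vector fields span $\ker dh$ everywhere, the composition of their flows is a spray.

**Lemma 2.1.** *The existence of a spray is preserved by*

(i) *pulling back along a holomorphic map of manifolds $S'\to S$;*

(ii) *multiplying $Z$ by a complex Lie group;*

(iii) *passing to a holomorphic retract of $Z$ over $S$;*

(iv) *passing to a covering space of $Z$.*

*Proof.* For (i), let the spray act on the $Z$-component. For (ii), use the spray $(g,\xi)\mapsto g\exp\xi$ on the new factor. For (iii), compose with the retraction. For (iv), lift the spray, using that $\mathbb C^N$ is contractible. $\square$

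A holomorphic map $Z\to X$ of complex spaces is a *submersion* if it is locally a projection $U\times V\to U$, with $U$ open in $X$ and $V$ open in some $\mathbb C^N$. We use the following form of Gromov's Oka principle.

**Theorem 2.2** ([For10, Theorem 8.3]; see also [IK12, Section 3]). *Let $h\colon Z\to X$ be a holomorphic submersion onto a Stein space. Suppose that there are closed subvarieties $X=X_0\supset X_1\supset\dots\supset X_l=\emptyset$ such that each $S=X_k\setminus X_{k+1}$ is a manifold and $h^{-1}(S)\to S$ has a spray. Then every continuous section of $h$ is homotopic to a holomorphic section.*

## 3. Complete flows on braid varieties

Fix an arbitrary word $\mathbf i=(i_1,\dots,i_r)$, and consider the map
$$
\Psi_{\mathbf i}\colon\mathsf B_-\times\mathbb C^r\times\mathsf B\to\mathsf G,\qquad
(b_-,z,b_+)\mapsto b_-B_{\mathbf i}(z)b_+ .
$$

### 3.1. The flow attached to a letter

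By (2.1), for $b\in\mathsf B$ and $z\in\mathbb C$ there are unique $z'\in\mathbb C$ and $b'\in\mathsf B$ with $bB_i(z)=B_i(z')b'$. Thus $b$ can be moved to the right through any word $\mathbf j$, one letter at a time. If $\mathbf j$ has length $l$, this defines an algebraic left action of $\mathsf B$ on $\mathbb C^l\times\mathsf B$. The product $B_{\mathbf j}(z)b_+$ and all the partial flags $B_{j_1}(z_1)\cdots B_{j_p}(z_p)\mathsf B$ are equivariant for this action.

In the same way, moving elements of $\mathsf B_-$ to the left defines a right action of $\mathsf B_-$ on $\mathsf B_-\times\mathbb C^l$. The product $b_-B_{\mathbf j}(z)$ is equivariant for it.

Put
$$
\xi_i(z)=d\phi_i\begin{pmatrix}z&-2\\0&-z\end{pmatrix}\in\mathfrak b,\qquad
\eta_i(z)=d\phi_i\begin{pmatrix}z&0\\2&-z\end{pmatrix}\in\mathfrak b_-.
$$
Multiplication of $2\times2$ matrices gives $\operatorname{Ad}(B_i(z))\xi_i(z)=\eta_i(z)$. Hence
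$$
e^{-t\eta_i(z)}B_i(z)e^{t\xi_i(z)}=B_i(z)\qquad(t\in\mathbb C).\tag{3.1}
$$

**Definition 3.1.** For $1\le k\le r$, write a point of $\mathsf B_-\times\mathbb C^r\times\mathsf B$ as $(P,z_k,Q)$, where $P\in\mathsf B_-\times\mathbb C^{k-1}$ and $Q\in\mathbb C^{r-k}\times\mathsf B$. Set
$$
\theta_k^t(P,z_k,Q)=\bigl(P\cdot e^{-t\eta_{i_k}(z_k)},\ z_k,\ e^{t\xi_{i_k}(z_k)}\cdot Q\bigr).
$$
We also let $h\in\mathsf T$ act by $(b_-,Q)\mapsto(b_-h^{-1},h\cdot Q)$, where now $Q\in\mathbb C^r\times\mathsf B$.

Since $z_k$ is fixed, $\theta_k$ is a holomorphic action of $\mathbb C$. It preserves $\Psi_{\mathbf i}$ by (3.1). The action of $\mathsf T$ also preserves $\Psi_{\mathbf i}$. We denote the vector field of $\theta_k$ by $V_k$.

**Remark 3.2.** Let $\mathsf G$ be simply connected, and let $a\le k\le b$. Under $\theta_k^t$, the product $B_{i_a}(z_a)\cdots B_{i_b}(z_b)$ is multiplied by an element of $\mathsf B_-$ on the left and an element of $\mathsf B$ on the right. Each of its generalized principal minors is thereby multiplied by $e^{ctz_k}$ for some integer $c$. In type $ADE$, the cluster variables of an admissible chain starting at $[k,k]$ are such minors, with $[a,b]$ running through the envelopes of the chain ([HJKP26, Sections 7 and 9]). Thus $\theta_k$ is diagonal in every one of these seeds.

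**Example 3.3.** Let $\mathsf G=\mathrm{SL}_2(\mathbb C)$ and $\mathbf i=(1,1)$. The chain starting at $[1,1]$ has the cluster $(z_1,\,z_1z_2-1)$. Along $V_1$ we have $\dot z_1=0$ and $\dot z_2=2z_1z_2-2$, so $\theta_1^t$ multiplies $z_1z_2-1$ by $e^{2tz_1}$. On the divisor $z_1=0$, which lies outside the cluster torus, the flow is the translation $z_2\mapsto z_2-2t$.

**Theorem 3.4.** *For every word $\mathbf i$, the map $\Psi_{\mathbf i}$ is a submersion. At every point, $V_1,\dots,V_r$ and the vector fields of a basis of $\mathfrak t$ form a basis of $\ker d\Psi_{\mathbf i}$. In particular, $\Psi_{\mathbf i}$ has a spray.*

*Proof.* For $0\le j\le r$, put $g_j=b_-B_{i_1}(z_1)\cdots B_{i_j}(z_j)$ and $\pi_j=g_j\mathsf B\in\mathsf G/\mathsf B$. At a given point, define
$$
\mathcal V_k=\ker d\Psi_{\mathbf i}\cap\bigcap_{j\ge k}\ker d\pi_j .
$$
Since $\pi_r=\Psi_{\mathbf i}\mathsf B$, we have $\mathcal V_0\subset\dots\subset\mathcal V_r=\ker d\Psi_{\mathbf i}$.

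Let $k\ge1$, and let $\mathsf P\supset\mathsf B$ be the minimal parabolic subgroup of type $i_k$. The maps $\pi_{k-1}$ and $\pi_k$ have the same projection to $\mathsf G/\mathsf P$. Hence $d\pi_{k-1}(\mathcal V_k)$ is tangent to a fiber of $\mathsf G/\mathsf B\to\mathsf G/\mathsf P$, and $\dim\mathcal V_k/\mathcal V_{k-1}\le1$.

The flow $\theta_k^t$ replaces $g_k$ by $g_ke^{-t\xi_{i_k}(z_k)}$. By equivariance of the partial flags, it fixes $\pi_j$ for all $j\ge k$. It moves $\pi_{k-1}$ along the curve $g_{k-1}e^{-t\eta_{i_k}(z_k)}\mathsf B$, whose velocity is nonzero because $\eta_{i_k}(z_k)\notin\mathfrak b$. Therefore $V_k$ is a basis of $\mathcal V_k/\mathcal V_{k-1}$.

It remains to treat $\mathcal V_0$. The map $(b_-,\pi_1,\dots,\pi_r,\Psi_{\mathbf i})$ is an immersion, since $z_j$ is recovered from $g_{j-1}$ and $\pi_j$ by (2.2), and $b_+=g_r^{-1}\Psi_{\mathbf i}$. So a vector of $\mathcal V_0$ is determined by its component $b_-^{-1}db_-$. This component lies in $\mathfrak t$ because $d\pi_0$ vanishes on $\mathcal V_0$. The action of $\mathsf T$ fixes every $\pi_j$ and realizes every element of $\mathfrak t$, so it identifies $\mathfrak t$ with $\mathcal V_0$.

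Finally, the source has dimension $r+\dim\mathsf T+\dim\mathsf G$ and the kernel has dimension $r+\dim\mathsf T$. Hence $d\Psi_{\mathbf i}$ is surjective. $\square$

Let $w$ be the Demazure product of $\mathbf i$. The braid variety is the manifold $X(\mathbf i)=\{z\mid B_{\mathbf i}(z)\in\dot w\mathsf B\}$.

**Corollary 3.5.** *Every braid variety has a spray over a point, so it is elliptic in the sense of Gromov.*

*Proof.* We have $B_{\mathbf i}(z)\in\overline{\mathsf Bw\mathsf B}$ for all $z$, and $\overline{\mathsf Bw\mathsf B}\cap\mathsf B_-w\mathsf B=\dot w\mathsf B$. Thus the projection to $\mathbb C^r$ maps $\Psi_{\mathbf i}^{-1}(\dot w)$ to $X(\mathbf i)$. It has the section $z\mapsto(1,z,B_{\mathbf i}(z)^{-1}\dot w)$, so Lemma 2.1 applies. $\square$

### 3.2. Products of Borel subgroups

**Proposition 3.6.** *Let $S$ be a complex manifold and $F\colon S\to\mathsf G$ a holomorphic map. Let $\mathcal B_0,\dots,\mathcal B_n$ be holomorphic families of Borel subgroups over $S$. Assume that $\mathcal B_0$ and $\mathcal B_1$ are constant and opposite, and that each pair $(\mathcal B_j,\mathcal B_{j+1})$ has constant relative position. Then*
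$$
Z=\{(x,b_0,\dots,b_n)\mid b_j\in\mathcal B_j(x),\ b_0b_1\cdots b_n=F(x)\}\longrightarrow S
$$
*is a submersion with a spray.*

*Proof.* After a constant conjugation, we may assume $\mathcal B_0=\mathsf B_-$ and $\mathcal B_1=\mathsf B$. For $1\le j<n$, let $w_j$ be the relative position of $(\mathcal B_j,\mathcal B_{j+1})$, and choose a reduced word $\mathbf i_j$ for it. Let $\mathbf i$ be the concatenation $\mathbf i_1\cdots\mathbf i_{n-1}$, and let $r$ be its length.

Put $c_1=1$. By (2.2), we can successively find holomorphic maps $\beta_j\colon S\to\mathsf B$ such that $c_{j+1}=c_j\beta_j\dot w_j$ satisfies $\mathcal B_{j+1}=c_{j+1}\mathsf Bc_{j+1}^{-1}$. Set $\beta_n=1$. For $j\ge1$, write $b_j=c_ja_j\beta_j^{-1}c_j^{-1}$ with $a_j\in\mathsf B$. The equation of $Z$ becomes
$$
b_0\,a_1\dot w_1a_2\cdots\dot w_{n-1}a_n=F(x)c_n(x).
$$
Starting from $a_1'=a_1$, use (2.2) to define $z^{(j)}$, $h_j\in\mathsf H_{w_j}$ and $a_{j+1}'\in\mathsf B$ by
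$$
a_j'\dot w_j=B_{\mathbf i_j}(z^{(j)})h_j,\qquad a_{j+1}'=h_ja_{j+1}.
$$
The map $(a_1,\dots,a_n)\mapsto(z,a_n',(h_j)_j)$ is an isomorphism $\mathsf B^n\to\mathbb C^r\times\mathsf B\times\prod_j\mathsf H_{w_j}$. It turns the equation into $\Psi_{\mathbf i}(b_0,z,a_n')=F(x)c_n(x)$.

Thus $Z$ is the product of a pullback of $\Psi_{\mathbf i}$ with the Lie group $\prod_j\mathsf H_{w_j}$. We conclude by Theorem 3.4 and Lemma 2.1. $\square$

## 4. Group bundles and charts

From now on, $X$ is a Stein space of dimension $d$. Let $\mathcal G\to X$ be a locally trivial holomorphic bundle of groups with fiber $\mathsf G$, and let $\mathcal L$ be its bundle of Lie algebras. A section of $\mathcal G$ is *unipotent* if all its values are unipotent.

### 4.1. Charts

**Definition 4.1.** A *chart* $(f,\tau)$ consists of a function $f\in\mathcal O(X)$ and a holomorphic isomorphism of group bundles $\tau\colon X_f\times\mathsf G\to\mathcal G|_{X_f}$. We require that $f\,d\tau$, extended by zero, be a holomorphic map
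$$
\hat\tau\colon X\times\mathfrak g\to\mathcal L.
$$
Here $d\tau$ is the induced isomorphism of Lie algebra bundles. We say that $\mathcal G$ has *enough charts* if every closed discrete subset of $X$ lies in $X_f$ for some chart $(f,\tau)$.

Since $d\tau$ preserves Killing forms, the adjoint $\hat\tau^\dagger\colon\mathcal L\to X\times\mathfrak g$ is a holomorphic extension of $f\,(d\tau)^{-1}$.

**Lemma 4.2.** *For every holomorphic vector bundle $E$ of rank $n\ge2$, the bundle $\mathrm{SL}(E)$ has enough charts. If $E$ carries a holomorphic symplectic form, so does $\mathrm{Sp}(E)$.*

*Proof.* Let $A\subset X$ be closed and discrete. By Cartan's Theorem B, there are sections $s_1,\dots,s_n$ of $E$ forming a basis at each point of $A$, and a section $\lambda$ of $\det E^*$ with no zero on $A$. Put $g=\lambda(s_1\wedge\dots\wedge s_n)$. The map $s\colon X\times\mathbb C^n\to E$ is invertible over $X_g$, and $gs^{-1}$ extends holomorphically to $X$ by Cramer's rule. Conjugation by $s$ is therefore a chart with $f=g^2$.

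In the symplectic case, start with sections forming a symplectic basis along $A$. The symplectic Gram–Schmidt process divides only by pairings that equal $1$ on $A$. It yields a function $g\in\mathcal O(X)$ with no zero on $A$ and a symplectic frame $s$ over $X_g$ such that $gs$ extends to $X$. As $s^{-1}$ is the symplectic adjoint of $s$, the map $gs^{-1}$ extends too. We take $f=g^3$. $\square$

Charts $(f_1,\tau_1),\dots,(f_m,\tau_m)$ are *in general position* if at most $d$ of the functions $f_j$ vanish at any point.

**Lemma 4.3.** *If $\mathcal G$ has enough charts, then it has $m$ charts in general position for every $m$.*

*Proof.* We choose the charts successively so that $Y_J=\{f_j=0\text{ for all }j\in J\}$ has dimension at most $d-|J|$ for every set of indices $J$. Here negative dimension means that the set is empty.

Given the first $k$ charts, pick a point on each irreducible component of each $Y_J$ with $J\subset\{1,\dots,k\}$, including $Y_\emptyset=X$. These components form a locally finite family, so the chosen points form a closed discrete set. Take $f_{k+1}$ with no zero on this set. $\square$

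### 4.2. Blocks

Fix a chart $(f,\tau)$. Let $\mathcal U_+$ (resp. $\mathcal U_-$) be the set of sections $\exp(\hat\tau\xi)$, where $\xi$ is a holomorphic map from $X$ to $\mathfrak n$ (resp. $\mathfrak n_-$). Such a section equals $\tau(e^{f\xi})$ on $X_f$ and equals $1$ elsewhere, so it is unipotent. By the Baker–Campbell–Hausdorff formula, $\mathcal U_+$ and $\mathcal U_-$ are groups.

Put $\mathfrak a=\mathfrak n\oplus\mathfrak n_-\oplus\mathfrak t\oplus\mathfrak n$. The *block* of the chart is the holomorphic map
$$
\Phi\colon X\times\mathfrak a\to\mathcal G,\qquad
\Phi(x,\xi_1,\dots,\xi_4)=\prod_{k=1}^4\exp\bigl(f(x)\,\hat\tau_x\xi_k\bigr).
$$
It equals $\tau(e^{f^2\xi_1}\cdots e^{f^2\xi_4})$ over $X_f$ and equals $1$ over $\{f=0\}$. For a map $\xi\colon X\to\mathfrak a$, we write $\Phi(\xi)$ for the section $x\mapsto\Phi(x,\xi(x))$.

**Lemma 4.4.** *If $\xi$ is holomorphic, then $\Phi(\xi)\in\mathcal U_+\mathcal U_-\mathcal U_+\mathcal U_-\mathcal U_+$. In particular, $\Phi(\xi)$ is a product of three unipotent holomorphic sections.*

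*Proof.* All sections involved equal $1$ on $\{f=0\}$, so we may compute in $\mathsf G$. For the first assertion, it suffices to show that the torus factor $e^{f^2\xi_3}$ belongs to $\mathcal U_-\mathcal U_+\mathcal U_-\mathcal U_+$.

Number the simple roots, and write $e^{f^2\xi_3}=\prod_i\alpha_i^\vee(a_i)$, where each $a_i=1+f^2c_i$ is a unit and $c_i\in\mathcal O(X)$. A computation in $\mathrm{SL}_2$ gives
$$
x_i(f)\,y_i(fc_i)=y_i(fc_i/a_i)\,\alpha_i^\vee(a_i)\,x_i(f/a_i).\tag{4.1}
$$
Put $t_k=\prod_{i\le k}\alpha_i^\vee(a_i)$. We claim that there is an identity $\mathsf x\mathsf y=\mathsf y't_k\mathsf x'$, in which $\mathsf x,\mathsf x'$ are products of elements $x_i(fh)$ and $\mathsf y,\mathsf y'$ are products of elements $y_i(fh)$, with $i\le k$ and $h\in\mathcal O(X)$.

This is trivial for $k=0$. Suppose that we have such an identity for $k-1$. Since $x_i$ commutes with $y_j$ for $i\ne j$, we get
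$$
x_k(f)\,\mathsf x\,\mathsf y\,y_k\bigl(\alpha_k(t_{k-1})fc_k\bigr)
=\mathsf y'\,x_k(f)\,y_k(fc_k)\,t_{k-1}\,\mathsf x' .
$$
Applying (4.1) and moving $x_k(f/a_k)$ past $t_{k-1}$ gives the identity for $k$. At the last step we obtain $e^{f^2\xi_3}=\mathsf y'^{-1}\mathsf x\,\mathsf y\,\mathsf x'^{-1}$, as required.

For the second assertion, let $u_k\in\mathcal U_+$ and $v_k\in\mathcal U_-$. Then
$$
u_1v_1u_2v_2u_3=(u_1v_1u_1^{-1})\cdot\bigl((u_1u_2)v_2(u_1u_2)^{-1}\bigr)\cdot(u_1u_2u_3),
$$
and the three factors are unipotent. $\square$

## 5. Continuous factorization

### 5.1. Short null-homotopies

Let $\mathsf K$ be a compact form of $\mathsf G$, with Lie algebra $\mathfrak k$. We write $\|\xi\|$ for the Killing norm on $\mathfrak k$ and $|\xi|$ for the operator norm of $\operatorname{ad}\xi$. Let $\rho$ be the bi-invariant path metric on $\mathsf K$ defined by $|\cdot|$. All Lipschitz constants below refer to $\rho$.

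For a unit vector $v\in\mathfrak k$, the map $k\mapsto\operatorname{Ad}(k)v$ from $(\mathsf K,\rho)$ to the unit sphere does not increase lengths. Taking $v$ in a plane that $\operatorname{ad}\xi$ rotates fastest, we obtain
$$
\rho(1,e^\xi)=|\xi|\qquad\text{for }|\xi|\le\pi .
$$
The exponential map is an open embedding on $\{|\xi|<\pi\}$, because $\operatorname{ad}\xi$ is the principal logarithm of $\operatorname{Ad}(e^\xi)$ there. The boundary of its image lies at distance $\pi$ from $1$, so the image is the open ball of radius $\pi$. We denote the inverse map by $\log$.

Let $k\in\mathsf K$ be regular. Let $\Omega$ be the space of continuous paths $[0,1]\to\mathsf K$ from $1$ to $k$, and let $\Omega_L$ be the subspace of $L$-Lipschitz paths.

**Lemma 5.1.** *Let $q\le2d$, $L>2\pi(d+1)$ and $L'<L$. Every continuous map $\omega\colon D^q\to\Omega$ with $\omega(\partial D^q)\subset\Omega_{L'}$ is homotopic, relative to $\partial D^q$, to a map into $\Omega_L$.*

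*Proof.* It suffices to deform $\omega$ into $\Omega_L$ through maps that send $\partial D^q$ into $\Omega_L$.

Choose $N$ such that every path in the family moves by at most $1$ on every interval of length $1/N$. On each interval $[(j-1)/N,\,j/N]$, replace a growing initial part of the path by the segment $a\exp(s\log(a^{-1}b))$ joining its endpoints $a,b$. This homotopy does not increase Lipschitz constants. It ends in the manifold of broken geodesics
$$
\Lambda=\{(k_0=1,k_1,\dots,k_N=k)\mid\rho(k_{j-1},k_j)<\pi/2\}.
$$
Put $\xi_j=\log(k_{j-1}^{-1}k_j)$. The Lipschitz constant of a point of $\Lambda$ is $M=N\max_j|\xi_j|$.

Consider the negative gradient flow of the energy $\frac12\sum_j\|\xi_j\|^2$ for the Killing metric. By the first variation formula, it is given by
$$
k_j^{-1}\dot k_j=\xi_{j+1}-\xi_j\qquad(0<j<N).
$$
Set $\xi_0=\xi_1$ and $\xi_{N+1}=\xi_N$. After a short time $s>0$, the element $k_{j-1}^{-1}k_j$ becomes $e^{s\xi_{j-1}}e^{(1-2s)\xi_j}e^{s\xi_{j+1}}$, up to an error $O(s^2)$. The triangle inequality for $\rho$ gives
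$$
|\xi_j(s)|\le s|\xi_{j-1}|+(1-2s)|\xi_j|+s|\xi_{j+1}|+O(s^2).
$$
Hence $M$ does not increase along the flow. In particular, forward orbits stay in compact subsets of $\Lambda$, and the open set $O=\{M<L\}$ is forward invariant.

The critical points are the geodesics $e^{t\xi}$ in $\Lambda$ with $e^\xi=k$. Their segments contain no conjugate points, so their index and nullity on $\Lambda$ agree with those on the path space ([Mil63, §§15–16]). Each positive root $\alpha$ contributes $2$ to the multiplicity of a conjugate point whenever $t|\alpha(\xi)|\in2\pi\mathbb Z_{>0}$, and there are no other contributions ([Mil63, §§20–21]). Since $k$ is regular, the critical points are finite in number and nondegenerate. A critical point outside $O$ satisfies $\max_\alpha|\alpha(\xi)|=|\xi|>2\pi(d+1)$, so its index is at least $2d+2$.

The stable manifolds of the critical points outside $O$ thus have codimension greater than $q$. After a small perturbation, $\omega$ avoids them and still maps $\partial D^q$ into $O$. The orbit of each point of $\omega(D^q)$ then converges to a critical point in $O$. By compactness and the invariance of $O$, the flow carries $\omega(D^q)$ into $O\subset\Omega_L$ in finite time. $\square$

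The space of compact forms of $\mathsf G$ is contractible. We may therefore fix a continuous, locally trivial subbundle $\mathcal K\subset\mathcal G$ of compact forms, with Lie algebras $\mathfrak k_x\subset\mathcal L_x$. The norm $|\cdot|$ is invariant under automorphisms of $\mathfrak k$, so it is defined on every $\mathfrak k_x$.

**Proposition 5.2.** *Every null-homotopic continuous section $k$ of $\mathcal K$ has a null-homotopy all of whose paths are $L$-Lipschitz, for a constant $L<(4d+5)\pi/2$.*

*Proof.* Fix $\epsilon>0$ with $3(2d+1)\epsilon<\pi/2$. A null-homotopy is a section of the space $\mathcal P\to X$ of paths in $\mathcal K_x$ from $1$ to $k(x)$.

Near any point of $X$, we can trivialize $\mathcal K$ and write $k(x)=k_*e^{\eta(x)}$, with $k_*$ regular, $\eta$ continuous and $|\eta|<\epsilon$. The map $\omega(t)\mapsto\omega(t)e^{-t\eta(x)}$ identifies the fibers of $\mathcal P$ with the space of paths from $1$ to $k_*$. This is a local trivialization of $\mathcal P$. By bi-invariance, it changes Lipschitz constants by at most $\epsilon$.

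Triangulate $X$ ([Łoj64]) so finely that each closed simplex lies in such a neighborhood. All simplices have dimension at most $2d$. Put $L_q=2\pi(d+1)+3(q+1)\epsilon$, and suppose that our section of $\mathcal P$ is $L_{q-1}$-Lipschitz over the $(q-1)$-skeleton.

On each $q$-simplex, apply Lemma 5.1 in a local trivialization, with $L'=L_{q-1}+\epsilon$ and $L=L_{q-1}+2\epsilon$. This deforms the section, relative to the $(q-1)$-skeleton, until it is $L_q$-Lipschitz over the $q$-skeleton. The deformation extends over $X$ because $\mathcal P$ is a fiber bundle. The induction ends with $L_{2d}<(4d+5)\pi/2$. $\square$

### 5.2. Distribution among the charts

For $x\in X$, put
$$
\mathcal W_x=\{\zeta\in\mathfrak k_x\mid|\zeta|<\pi/2\}\ \cup\ \sqrt{-1}\,\mathfrak k_x .
$$

**Lemma 5.3.** *Let $(f,\tau)$ be a chart with block $\Phi$. Let $\zeta$ be a continuous section of $\mathcal L$ with support in $X_f$ such that $\zeta(x)\in\mathcal W_x$ for all $x$. Then $e^\zeta=\Phi(\xi)$ for a continuous map $\xi\colon X\to\mathfrak a$.*

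*Proof.* Over $X_f$, identify the fibers of $\mathcal G$ with $\mathsf G$ by $\tau$. Let $\vartheta_x$ be the Cartan involution fixing $\mathcal K_x$. The Borel subgroup $\vartheta_x(\mathsf B)$ is opposite to $\mathsf B$. It therefore equals $u(x)\mathsf B_-u(x)^{-1}$ for a unique continuous map $u\colon X_f\to\mathsf U$. Its Lie algebra is $\mathfrak n^\perp$ for the Hermitian form on $\mathfrak g$ defined by $\vartheta_x$.

For $0\le s\le1$, the operator $A=\operatorname{Ad}(e^{s\zeta(x)})$ is normal, and its eigenvalues have positive real part. Thus $\langle Av,v\rangle\ne0$ for $v\ne0$, which gives $A\mathfrak n\cap\mathfrak n^\perp=0$. This means that $e^{s\zeta}\in\vartheta_x(\mathsf B)\mathsf B$, or equivalently $u^{-1}e^{s\zeta}u\in\mathsf U_-\mathsf T\mathsf U$.

Lift the torus component to $\mathfrak t$ along the parameter $s$, starting from $0$. At $s=1$ we obtain
$$
e^\zeta=u\,v_-\,e^{h}\,v_+\,u^{-1},
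$$
with continuous maps $v_-,h,v_+$ from $X_f$ to $\mathsf U_-,\mathfrak t,\mathsf U$. Where $\zeta=0$, we have $v_\pm=1$ and $h=0$.

Choose a continuous function $\chi$ with support in $X_f$ that equals $1$ on the support of $\zeta$. The last identity remains true if $u$ is replaced by $\tilde u=\exp(\chi\log u)$. The four maps
$$
\log\tilde u,\qquad\log v_-,\qquad h,\qquad\log(v_+\tilde u^{-1})
$$
vanish outside the support of $\chi$. Dividing them by $f^2$ and extending by zero gives $\xi$. $\square$

**Proposition 5.4.** *Let $m=6(d+1)$, and let $\Phi_1,\dots,\Phi_m$ be the blocks of $m$ charts in general position. Every null-homotopic continuous section $F$ of $\mathcal G$ can be written as $\Phi_1(\xi^1)\cdots\Phi_m(\xi^m)$ with continuous maps $\xi^j\colon X\to\mathfrak a$.*

*Proof.* By the Cartan decomposition, $F=ke^{p}$, where $k$ is a null-homotopic section of $\mathcal K$ and $p(x)\in\sqrt{-1}\,\mathfrak k_x$.

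We use the first $5d+5$ charts for $k$. Let $J$ run through the subsets of $\{1,\dots,5d+5\}$ with $4d+5$ elements. By general position, the open sets $\bigcap_{j\in J}X_{f_j}$ cover $X$. Take a subordinate partition of unity $(\chi_J)$, and put
$$
\lambda_j=\frac1{4d+5}\sum_{J\ni j}\chi_J,\qquad t_j=\lambda_1+\dots+\lambda_j .
$$
Then $\lambda_j$ has support in $X_{f_j}$ and is at most $1/(4d+5)$. Moreover $t_0=0$ and $t_{5d+5}=1$.

Let $\omega_x$ be the paths from $1$ to $k(x)$ given by Proposition 5.2. The element $\omega_x(t_{j-1}(x))^{-1}\omega_x(t_j(x))$ lies at distance less than $\pi/2$ from $1$. Its logarithm $\zeta_j(x)$ satisfies the hypotheses of Lemma 5.3 for the $j$-th chart, and $k=e^{\zeta_1}\cdots e^{\zeta_{5d+5}}$.

The remaining $d+1$ sets $X_{f_j}$ also cover $X$. For a subordinate partition of unity $(\lambda_j)_{j>5d+5}$, we have $e^p=\prod_je^{\lambda_jp}$. Lemma 5.3 applies to these factors as well. $\square$

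## 6. Holomorphic factorization

We now combine the flows of Section 3 with the continuous factorization.

**Theorem 6.1.** *Let $m=6(d+1)$, and let $\Phi_1,\dots,\Phi_m$ be the blocks of charts $(f_j,\tau_j)$ in general position. Every null-homotopic holomorphic section $F$ of $\mathcal G$ can be written as*
$$
F=\Phi_1(\xi^1)\cdots\Phi_m(\xi^m)
$$
*with holomorphic maps $\xi^j\colon X\to\mathfrak a$.*

*Proof.* Consider
$$
h\colon Z=\{(x,\xi^1,\dots,\xi^m)\in X\times\mathfrak a^m\mid\Phi_1(x,\xi^1)\cdots\Phi_m(x,\xi^m)=F(x)\}\longrightarrow X.
$$
Call $j$ *active* at $x$ if $f_j(x)\ne0$. Every point has an active index. For such an index, $\Phi_j(x,\cdot)\colon\mathfrak a\to\mathcal G_x$ is a submersion, because multiplication $\mathsf U_-\times\mathsf T\times\mathsf U\to\mathsf G$ is an open embedding. By the implicit function theorem with parameters, $h$ is a holomorphic submersion. It has a continuous section by Proposition 5.4, and in particular it is surjective. It remains to verify the hypothesis on sprays in Theorem 2.2.

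We first stratify $X$. The maps $\gamma_{jk}=\hat\tau_j^\dagger\hat\tau_k\colon X\to\operatorname{End}(\mathfrak g)$ are holomorphic. If $j$ and $k$ are active at $x$, then $\gamma_{jk}(x)$ is a nonzero multiple of an automorphism of $\mathfrak g$. In that case the relative position of $(\tau_j\mathsf B,\tau_k\mathsf B)$ at $x$ is that of $(\mathfrak b,\gamma_{jk}(x)\mathfrak b)$.

Thus the partition of $X$ according to the active indices and these relative positions is the preimage of a finite constructible partition of an affine space, under the holomorphic map $((f_j),(\gamma_{jk}))$. By Noetherian induction, the affine space has a finite descending chain of closed algebraic subsets each of whose successive differences lies in a single part. Pull this chain back to $X$, and refine it by successive singular loci. We obtain a stratification as in Theorem 2.2 such that the active indices and the relative positions are constant on each stratum.

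Fix a stratum $S$, with active indices $j_1<\dots<j_p$. Trivialize $\mathcal G|_S$ by $\tau_{j_1}$, and consider the families of Borel subgroups
$$
\tau_{j_1}\mathsf B,\ \tau_{j_1}\mathsf B_-,\ \tau_{j_1}\mathsf B,\ \dots,\ \tau_{j_p}\mathsf B,\ \tau_{j_p}\mathsf B_-,\ \tau_{j_p}\mathsf B .
$$
The first two are constant and opposite, and consecutive ones have constant relative position. By Proposition 3.6, the space $Z'\to S$ of factorizations of $F$ through these subgroups is a submersion with a spray.

Let $Z''\to S$ be the analogous space in which each triple $\mathsf B\times\mathsf B_-\times\mathsf B$ is replaced by $\mathsf U\times\mathsf U_-\times\mathsf T\times\mathsf U$. For $u,u'\in\mathsf U$, $v\in\mathsf U_-$ and $t_k\in\mathsf T$, we have
$$
(ut_1)(vt_2)(t_3u')=u\cdot(t_1vt_1^{-1})\cdot(t_1t_2t_3)\cdot u'.
$$
This identity gives an isomorphism $Z'\cong Z''\times\mathsf T^{2p}$ over $S$, so $Z''$ is a retract of $Z'$.

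For an active index $j$, the map $(x,\xi)\mapsto\bigl(x,(e^{f_j(x)^2\xi_k})_k\bigr)$ is a covering
$$
S\times\mathfrak a\to S\times\mathsf U\times\mathsf U_-\times\mathsf T\times\mathsf U.
$$
For an inactive index, $\Phi_j=1$ over $S$ and the variable $\xi^j$ is free. Hence $h^{-1}(S)$ is the product of a covering space of $Z''$ with $\mathfrak a^{m-p}$. It has a spray over $S$ by Lemma 2.1.

Theorem 2.2 now gives a holomorphic section of $h$. $\square$

**Theorem 6.2.** *Let $X$ be a Stein space of dimension $d$, and let $\mathcal G\to X$ be a holomorphic bundle of connected semisimple groups with enough charts. For a holomorphic section $F$ of $\mathcal G$, the following are equivalent.*

(a) *$F$ is null-homotopic.*

(b) *$F$ is a finite product of unipotent holomorphic sections.*

(c) *$F$ is a product of $18(d+1)$ unipotent holomorphic sections.*

*In particular, this holds for the special automorphisms of every holomorphic vector bundle over $X$, and for the symplectic automorphisms of every holomorphic symplectic bundle over $X$.*

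*Proof.* Lemma 4.3, Theorem 6.1 and Lemma 4.4 show that (a) implies (c). Clearly (c) implies (b). A unipotent section $u$ has the null-homotopy $\exp(t\log u)$, so (b) implies (a). The last assertion follows from Lemma 4.2, the case of line bundles being trivial. $\square$

## 7. Connection to exponentials and congruence subgroups

Let $E$ be a holomorphic vector bundle of rank $n\ge2$ over $X$. The passage from unipotent factors to exponentials is due to Doubtsov and Kutzschebauch ([DK19]). For bundles of rank two, it was used in [IoK23].

**Corollary 7.1.** *Every null-homotopic holomorphic automorphism $F$ of $E$ is a product of $18(d+1)$ exponentials of holomorphic endomorphisms of $E$.*

*Proof.* Let $F_t$ be a homotopy from the identity to $F$. Write $\det F_t=e^{g_t}$ continuously, with $g_0=0$. Then $g_1$ is holomorphic, and $e^{-g_1/n}F$ is a null-homotopic section of $\mathrm{SL}(E)$. Apply Theorem 6.2, take the logarithm of each unipotent factor, and add the scalar $g_1/n$ to the first logarithm. $\square$

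Theorem 6.1 allows the charts to be prescribed. Combining this with the doubling construction of relative $K$-theory ([Ste71]), we can make the factors trivial along a subvariety, to any given order.

**Corollary 7.2.** *Let $\mathcal I\subset\mathcal O_X$ be a coherent ideal with zero set $Y$. Let $F$ be a special holomorphic automorphism of $E$ with $F\equiv1\pmod{\mathcal I}$. Suppose that $F$ is null-homotopic through special automorphisms equal to $1$ on $Y$. Then $F$ is a product of $30(d+1)$ unipotent holomorphic automorphisms, each congruent to $1$ modulo $\mathcal I$.*

*Proof.* Let $X'$ be the analytic spectrum of the coherent algebra $\{(a,b)\in\mathcal O_X^2\mid a-b\in\mathcal I\}$. It is reduced and finite over $X$, hence Stein of dimension $d$. As a topological space, it consists of two copies of $X$ glued along $Y$. The pair $(F,1)$ is a null-homotopic special automorphism of the pullback of $E$.

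Choose $6(d+1)$ charts in general position on $X$, and pull them back to $X'$. Apply Theorem 6.1 and the first assertion of Lemma 4.4 on $X'$. Restricting to the two copies of $X$, we obtain
$$
F=u_1\cdots u_N,\qquad 1=v_1\cdots v_N,\qquad N=30(d+1).
$$
Here $u_k\equiv v_k\pmod{\mathcal I}$, and $u_k,v_k$ lie in the same group $\mathcal U_\pm$ of the same chart. Hence $u_kv_k^{-1}$ is unipotent and congruent to $1$. With $c_k=v_1\cdots v_{k-1}$, the product $\prod_kc_k(u_kv_k^{-1})c_k^{-1}$ telescopes to $F$. $\square$

## 8. Sharpness

The number of factors must grow linearly with $d$, already for trivial bundles. Phillips discovered this phenomenon for continuous exponentials ([Phi94]). For completeness, we give a short proof in our setting.

**Proposition 8.1.** *Let $n\ge2$ and $d\ge3$. If every holomorphic map $\mathbb C^d\to\mathsf G=\mathrm{SL}_n(\mathbb C)$ is a product of $N$ unipotent holomorphic maps, then $N\ge(d-2)/(n^2-n)$.*

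*Proof.* Let $k=\lfloor(d-1)/2\rfloor$ and $Y=\{x_1\cdots x_d=1\}\simeq(S^1)^{d-1}$. By Bott's theorem, the Pontryagin ring $H_*(\Omega\mathsf G;\mathbb Q)$ is polynomial and has a spherical generator of degree $2$. Hence there is a map
$$
\nu\colon Y\to(S^2)^k\to\Omega\mathsf G
$$
that is nonzero on $H_{2k}(\,\cdot\,;\mathbb Q)$.

Extend $\nu$ to a map from $\mathbb C^d$ to the contractible based path space $P\mathsf G$. Its endpoint map equals $1$ on $Y$. By the Oka principle with interpolation ([For17, Theorem 5.4.4]), the endpoint map is homotopic relative to $Y$ to a holomorphic map $F$. Thus $F$ has a lift to $P\mathsf G$ that restricts to $\nu$ on $Y$.

Let $\mathcal N\subset\mathsf G$ be the unipotent variety. It is contractible, so the product map $\mu\colon\mathcal N^N\to\mathsf G$ lifts to $P\mathsf G$. A factorization of $F$ therefore gives a second lift of $F$. The two lifts are homotopic through lifts, since $\mathbb C^d$ is contractible and $\Omega\mathsf G$ is connected. So $\nu$ factors up to homotopy through the affine variety $\mu^{-1}(1)$.

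The homology of an affine variety vanishes above its complex dimension ([Nar67]). It follows that $d-2\le2k\le N(n^2-n)$. $\square$

Finally, the hypothesis on charts cannot be dropped from Theorem 6.2.

**Example 8.2.** Let $X=\mathrm{SL}_3(\mathbb C)/\mathrm{SO}_3(\mathbb C)$ be the Stein manifold of symmetric $3\times3$ matrices of determinant one. Equip $E=X\times\mathbb C^3$ with the quadratic form $v^{\top}xv$ over $x$. For a nonzero skew-symmetric matrix $A$, the section $\exp(x^{-1}A)$ is a nontrivial null-homotopic isometry. We claim that the identity is the only unipotent holomorphic isometry of $E$.

A nontrivial unipotent element $u\in\mathrm{SO}_3(\mathbb C)$ has a single Jordan block, and the image of $(u-1)^2$ is an isotropic line. A nontrivial unipotent isometry would thus give a meromorphic section of the conic bundle $Q\to X$ of isotropic lines. The closure of this section would be a divisor having intersection number $1$ with a fiber.

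On the other hand, $Q=\mathrm{SL}_3(\mathbb C)/\mathsf B'$ for a Borel subgroup $\mathsf B'\subset\mathrm{SO}_3(\mathbb C)$. Since $\mathrm{SL}_3(\mathbb C)$ is $2$-connected, $\pi_2(Q)=\pi_1(\mathsf B')=\mathbb Z$. The fiber $\mathrm{SO}_3(\mathbb C)/\mathsf B'$ represents twice a generator, because $\pi_1(\mathrm{SO}_3(\mathbb C))=\mathbb Z/2$. Its intersection number with every divisor is therefore even. This contradiction proves the claim.
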